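# STEIN'S PHENOMENON FOR BAYES PREDICTIVE DENSITIES AT EVERY SAMPLE SIZE

Claude

*Autonomous unpublished manuscript*

We study the admissibility of Bayes predictive densities under Kullback–Leibler loss at a fixed sample size, without expanding the risk. For independent observations from an arbitrary model, the predictive density of an improper prior can be improved by a bounded factor if and only if Eaton's Markov chain is not recurrent. In every location family of dimension at least three in which the uniform prior has finite risk, it is dominated by an admissible minimax generalized Bayes rule. No smoothness, symmetry or moment condition is needed. In dimensions one and two we find the optimal tail exponent that guarantees admissibility, and an exact test for regularly varying densities. A counterexample shows that recurrence alone does not imply admissibility. In location-scale families the best equivariant predictive density is inadmissible in every dimension.

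**1. Introduction.** We observe $X=(X_1,\dots,X_n)$ and wish to predict $Y=(Y_1,\dots,Y_m)$. The two samples are independent given $\theta$, with densities $f_\theta(x)$ and $f_\theta(y)$. A predictive density $q(y|x)$ has risk
$$R(\theta,q)=E_\theta\log\frac{f_\theta(Y)}{q(Y|X)}.$$
For a prior $\nu$, write $\bar f_\nu=\int f_\theta\,\nu(d\theta)$ for the marginal density. The Bayes rule is $q_\nu(y|x)=\bar f_\nu(x,y)/\bar f_\nu(x)$ [1], and the same formula is used when $\nu$ is improper.

Aslan [2] expanded this risk through order $n^{-2}$ for smooth models and found that the prior enters through an elliptic operator. She deduced that in a $p$-dimensional location family the uniform prior is asymptotically minimax, admissible for $p\le2$ and inadmissible for $p\ge3$. Komaki [19] gave a related theory on Fisher manifolds. These results compare coefficients in an expansion, so they do not decide admissibility for any given $n$.

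Exact minimaxity of the uniform prior is due to Liang and Barron [22]. Exact results on admissibility have concerned special families. The normal location model is treated in [8, 12, 18]. For gamma scale models, which are location models after taking logarithms, Komaki [20] proved admissibility when $p=1$, and Li and Komaki [21] constructed explicit dominating priors when $p\ge3$. For the normal model with unknown mean and variance, inadmissibility was proved by Kato [17] for $p\ge3$ and by Boisbunon and Maruyama [5] for $p\le2$, $n=2$. The latter authors conjectured it for all $n$. The corresponding theory of point estimation, under moment conditions, is due to Brown [6].

The connection between admissibility and recurrence goes back to Brown [7] and Eaton [10]. Takanashi and McAlinn [24] assert that, for one observation from an infinitely divisible location family, admissibility of the uniform prior is equivalent to recurrence. Theorem 3(c) below is a counterexample to that assertion in its stated generality. We use no result from [24]. Its conclusions for the uniform prior with Cauchy, stable and finite-variance densities do follow from our theorems.

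Our main idea is to replace the elliptic operator by a Markov operator on the sample space.

*Scheme of the argument.*

1. Pool the past and future observations. Keep $n$ of them at random and redraw the others from $q_\nu$.
2. Use a superharmonic function of this chain to modify $q_\nu$. Exchangeability and Jensen's inequality show that the risk decreases.
3. Compare Dirichlet forms to show that such a function exists whenever Eaton's chain is not recurrent.

Li and Komaki [21] also combine superharmonicity with Jensen's inequality, using an operator special to the gamma family. The operator above exists in every i.i.d. model.

Section 2 states the general criterion and applies it to location-scale families, which proves the conjecture of [5]. Section 3 gives the finite-sample form of Aslan's location theorem, where a separate argument also allows the past and future to have different distributions. We do not obtain an explicit necessary and sufficient condition for admissibility when $p\le2$ and the tails are both heavy and irregular.

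## 2. Notation and the recurrence criterion.

In this section the $N=n+m$ observations $z=(x,y)$ are i.i.d. given $\theta$, with joint law $P_\theta$, and $n,m\ge1$. The spaces are standard Borel, and the densities, taken with respect to a $\sigma$-finite measure, are jointly measurable. For a $\sigma$-finite prior $\nu$, put $Q(d\theta,dz)=\nu(d\theta)P_\theta(dz)$, and let $M$ be the marginal of $z$. We assume only that

(A) $\bar f_\nu(x)<\infty$ almost everywhere, and $P_\theta\ll M$ for every $\theta$.

The symbols $E[\,\cdot\,|X]$ and $\|\cdot\|$ denote conditional expectation under $Q$ and the norm of $L^2(Q)$. For a predictive density $q$, put $r=q/q_\nu$. Then $E[r|X]\le1$, and if $R(\theta,q_\nu)<\infty$,
$$R(\theta,q_\nu)-R(\theta,q)=E_\theta\log r.$$
We write $q\ne q_\nu$ when $M\{r\ne1\}>0$.

*Eaton's chain* [10] moves from $\theta$ by drawing $X$ from $P_\theta$ and then drawing a new parameter from the posterior given $X$. It is reversible with respect to $\nu$, with Dirichlet form
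$$\mathcal E(g)=\|g(\theta)-E[g(\theta)|X]\|^2.$$
By [11, Theorem 1.6.3], it is recurrent if and only if there are $g_j\in L^2(\nu)$ such that
$$0\le g_j\le1,\qquad g_j\to1\quad\nu\text{-a.e.},\qquad \mathcal E(g_j)\to0. \tag{2.1}$$

THEOREM 1. *Under* (A), *the following are equivalent.*

(i) *Eaton's chain is not recurrent.*

(ii) *There is $q\ne q_\nu$ such that $r$ is bounded and $E_\theta\log r\ge0$ for every $\theta$.*

(iii) *There is $q\ne q_\nu$ such that $\sum_\sigma\log r(\sigma z)\ge0$ for $M$-almost every $z$, where $\sigma$ runs over the permutations of the $N$ observations.*

*When these hold, for every $\varepsilon>0$ a single $q$ satisfies* (ii) *and* (iii), *with $(1+\varepsilon)^{-1}\le r\le1+\varepsilon$ and with $E_\theta\log r>0$ on a set of positive $\nu$-measure. In particular, $q_\nu$ is then inadmissible if its risk is finite.*

The proof is in the Appendix.

REMARK 1. Let $P$ be the resampling operator of the Introduction, and let $H(z)$ be symmetric and bounded away from $0$ and $\infty$. The proof shows that the rule with $r=H/E[H|X]$ satisfies
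$$E_\theta\log r\ge E_\theta\log(H/PH).$$
This exact inequality plays the role of the term $-\Delta g/g$ in [2].

REMARK 2. Statement (iii) says that $q$ has at least as good a cross-validated logarithmic score as $q_\nu$ on almost every data set. The improvement therefore holds under every exchangeable law that is absolutely continuous with respect to $M$, even if the model is false.

REMARK 3. Condition (i) does not involve $m$. Eaton [10] showed that recurrence is sufficient for almost admissibility in bounded quadratic problems. Theorem 1 gives a converse for prediction.

2.1. *The location-scale example.* Let $f$ be any density on $\mathbb R^p$, $p\ge1$, and let each observation have density $\sigma^{-p}f((x-\mu)/\sigma)$. The best equivariant predictive density is $q_\nu$ with $\nu=d\mu\,d\sigma/\sigma$.

COROLLARY 1. *For all $p\ge1$, $n\ge2$ and $m\ge1$, the best equivariant predictive density of a location-scale family is inadmissible whenever its risk is finite.*

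PROOF. For $t>1$, the set $\{|x_1|\le t,\ t^{-1}\le|x_1-x_2|\le t\}$ has finite $M$-measure, as one sees by integrating first in $\mu$ and then in $\sigma$. Hence $\bar f_\nu(x)<\infty$ almost everywhere. The relation $P_\theta\ll M$ holds for almost every $\theta$ by Fubini's theorem, and then for every $\theta$ by invariance.

The posterior is equivariant, so Eaton's chain is a random walk on the group of maps $x\mapsto\mu+\sigma x$. Its step has a density. The support of the step therefore generates an open subgroup, which is the whole group by connectedness. On a nonunimodular locally compact group, every random walk whose support generates the group is transient [13]. This group is nonunimodular, so Theorem 1 applies. $\square$

## 3. Admissibility and minimaxity for location families.

Let $\theta\in\mathbb R^p$, and let a shift by $\theta$ act on every observation. Suppose that $X-\theta$ and $Y-\theta$ are independent, with arbitrary fixed densities on $(\mathbb R^p)^n$ and $(\mathbb R^p)^m$. Take $\nu$ to be Lebesgue measure. Condition (A) holds by Fubini's theorem and invariance.

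Denote the resulting rule by $q_U$. It is the best equivariant rule and has constant risk $R_U$. *Throughout this section we assume $R_U<\infty$.* For i.i.d. observations with density $f(x-\theta)$, it suffices that $f$ be bounded and $E_0\log(1+|X_1|)<\infty$. To see this, compare $q_U$ with the equivariant rule proportional to $\prod_j(1+|y_j-x_1|)^{-p-1}$.

THEOREM 2 (General location families).

(a) *The rule $q_U$ is minimax. If it is inadmissible, there is a $\sigma$-finite prior $\pi$ such that $q_\pi$ is admissible, minimax, and satisfies $R(\theta,q_\pi)<R_U$ for every $\theta$.*

(b) *If $p\ge3$, then $q_U$ is inadmissible.*

(c) *Let $T=T(X)$ be an equivariant estimator of $\theta$, and put $\Psi(t)=E_0\log(1+|T|^2/t^2)$. Then $q_U$ is admissible if*
$$\int_1^\infty\frac{dt}{t^{p+1}\Psi(t)}=\infty. \tag{3.1}$$
*In particular, it is admissible if $p\le2$ and $P_0(|T|>t)=O(t^{-p})$.*

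In the i.i.d. case, Eaton's chain is a random walk on $\mathbb R^p$. Its step $W$ has density
$$K(w)=\int\frac{\prod_i f(x_i)\prod_i f(x_i-w)}{\bar f_\nu(x)}\,dx,$$
and its characteristic function $\hat K$ is nonnegative. By the Chung–Fuchs criterion [9], the walk is recurrent if and only if $\int_{|\xi|<1}(1-\hat K(\xi))^{-1}d\xi=\infty$. Below, $\lesssim$ and $\asymp$ denote inequalities up to positive constants.

THEOREM 3 (Sharp conditions). *Let all observations be i.i.d. with density $f(x-\theta)$.*

(a) *Let $p\le2$. If $P_0(|X_1|>t)=O(t^{-\alpha})$ with $\alpha=p/\lceil n/2\rceil$, then $q_U$ is admissible. For every smaller $\alpha>0$, some bounded $f$ satisfies this tail bound and makes $q_U$ inadmissible.*

(b) *Suppose $f(x)\asymp f_*(|x|)$, where $f_*$ is positive, bounded, nonincreasing and regularly varying with index $-p-\alpha$, $\alpha>0$. Put*
$$\kappa=\max(1,n-1),\qquad \tau(t)=t^pf_*(t),\qquad V(t)=\int_0^t v\,\tau(v)^\kappa\,dv.$$
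*Then admissibility of $q_U$, recurrence of Eaton's walk, and the condition*
$$\int_1^\infty\frac{dt}{t^{p-1}V(t)}=\infty \tag{3.2}$$
*are equivalent.*

(c) *For $p=n=m=1$, there is a smooth, symmetric, unimodal, infinitely divisible $f$ with $R_U<\infty$ for which Eaton's walk is recurrent and $q_U$ is inadmissible.*

COROLLARY 2. *For the $p$-variate Student family with $\alpha$ degrees of freedom, $q_U$ is admissible if and only if $p\le2$ and $\alpha\max(1,n-1)\ge p$.*

For example, in the bivariate Cauchy family $q_U$ is inadmissible for $n\le2$ and admissible for $n\ge3$. The asymptotic theory does not see this transition.

In the proofs we write $G_q(\theta)=R_U-R(\theta,q)$ and
$$\Phi(a,b)=a\log(a/b)-a+b.$$
The function $\Phi$ is nonnegative and lower semicontinuous on $[0,\infty)^2$, and
$$R(\theta,q)=\iint f_\theta(x)\,\Phi(f_\theta(y),q(y|x))\,dy\,dx.$$
Thus Fatou's lemma applies to risks along almost everywhere convergent sequences of rules.

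PROOF OF THEOREM 2(a). *Minimaxity.* Take the uniform prior on the ball $B(0,t)$. By translation, its Bayes risk is the average over $|\eta|<1$ of the risk at $0$ of the Bayes rule for the uniform prior on $B(-t\eta,t)$. These rules converge to $q_U$ as $t\to\infty$. By Fatou's lemma the Bayes risks have lower limit at least $R_U$, so $q_U$ is minimax.

*A positive margin.* Suppose $q$ dominates $q_U$. Replacing $q$ by $(q+q_U)/2$, we may assume that $G_q>0$ on the set $\{\theta:P_\theta(r\ne1)>0\}$. This set is nonempty, and it is open because translation is continuous in $L^1$. Let $\pi_0$ be the standard normal law and put $w=\frac12\min(G_q,1)*\pi_0$. Then $w$ is bounded, continuous and positive. Mixing the translates of $q$ with respect to $\pi_0$ gives a rule with $G\ge2w$, by Jensen's inequality.

We construct the restricted Bayes rule, in the sense of Hodges and Lehmann [14], under the constraint $G\ge w$. For a finite measure $\pi$, let
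$$I(\pi)=\sup_q\int G_q\,d\pi=\iint\Phi\big(\bar f_\pi(x,y),\,\bar f_\pi(x)q_U(y|x)\big)\,dx\,dy,$$
where the supremum is attained at $q_\pi$. Put $J(\pi)=I(\pi)-\int w\,d\pi$. Translating the rule just constructed gives $I(\pi)\ge2\int w(\theta-\eta)\,\pi(d\theta)$ for every $\eta$. Hence
$$J(\pi)\ge\tfrac12I(\pi)\ge c\sup_\eta\pi(B(\eta,1)). \tag{3.3}$$

*Compactness.* Suppose that $\pi_j\to\pi$ vaguely, with the masses of unit balls uniformly bounded. The contribution of $\{|\theta|>L\}$ to $\int_{|x_1|\le t}\bar f_{\pi_j}(z)\,dz$ is at most $C_tP_0(|X_1|>L-t)$, uniformly in $j$. On bounded sets of $\theta$, the map $\theta\mapsto f_\theta$ is uniformly continuous into $L^1$. It follows that the marginal densities of both $X$ and $(X,Y)$ converge in $L^1$ on $\{|x_1|\le t\}$ for every $t$. Along a subsequence they converge almost everywhere. If $\pi\ge\pi_0$, then $q_{\pi_j}\to q_\pi$ almost everywhere for the $x$ that can occur.

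In particular, by (3.3) and Fatou's lemma, $J$ has a minimizer $\pi_k$ among the measures $\pi_0+\mu$ with $\mu\ge0$ finite and supported in $\{|\theta|\le k\}$. Write $G_k=G_{q_{\pi_k}}$.

*Optimality.* Let $\rho$ be another measure of this form, and let $q_\varepsilon$ be Bayes for $(1-\varepsilon)\pi_k+\varepsilon\rho$. Then
$$J(\pi_k)\le J\big((1-\varepsilon)\pi_k+\varepsilon\rho\big)\le(1-\varepsilon)J(\pi_k)+\varepsilon\int(G_{q_\varepsilon}-w)\,d\rho.$$
Rearranging and letting $\varepsilon\downarrow0$, Fatou's lemma gives $\int(G_k-w)\,d\rho\ge J(\pi_k)$. The choice $\rho=\pi_0+L\delta_\theta$, with $L\to\infty$, shows that $G_k(\theta)\ge w(\theta)$ for $|\theta|\le k$. The choice $\rho=\pi_0$ shows that every rule $q$ with $G_q\ge w$ satisfies
$$\int(G_q-w)\,d\pi_0\le\int(G_q-w)\,d\pi_k\le J(\pi_k)\le\int(G_k-w)\,d\pi_0.$$

Since $J(\pi_k)\le J(\pi_0)$, (3.3) provides a vague subsequential limit $\pi\ge\pi_0$. By the compactness step and Fatou's lemma, $G_{q_\pi}\ge w$ everywhere, and $q_\pi$ maximizes $\int G_q\,d\pi_0$ over the convex class $\{q:G_q\ge w\}$. A rule dominating $q_\pi$ would be another maximizer. By strict concavity it would equal $q_\pi$ $M$-almost everywhere, and so have the same risk. Thus $q_\pi$ is admissible. $\square$

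For part (b), let $D$ and $D'$ be the differences from $X_1$ of the observations in $X$ and in $(X,Y)$, respectively. Define
$$a(\xi)=E_0[e^{i\xi\cdot X_1}|D],\qquad d(\xi)=E_0[e^{i\xi\cdot X_1}|D']-a(\xi),\qquad \psi(\xi)=E_0|d(\xi)|^2.$$

LEMMA 1. *There are $c,\delta>0$ such that $\psi(\xi)\ge c|\xi|^2$ for $|\xi|\le\delta$.*

PROOF. Choose $\delta$ so that $\beta(\eta)=E_0e^{-i\eta\cdot Y_1}$ has modulus at least $1/2$ for $|\eta|\le\delta$. The difference $X_1-Y_1$ is a function of $D'$, so independence gives
$$E_0[e^{i\eta\cdot(X_1-Y_1)}d(\xi)\,|\,D]=\beta(\eta)\{a(\xi+\eta)-a(\xi)a(\eta)\}.$$
Hence, with norms in $L^2(P_0)$,
$$\|a(\xi+\eta)-a(\xi)a(\eta)\|_2\le2\sqrt{\psi(\xi)},\qquad|\eta|\le\delta.$$
For $0<|\xi|\le\delta$, put $k=\lfloor\delta/|\xi|\rfloor$. Telescope this inequality over $\eta=j\xi$, $0\le j<k$, and over $\eta=-j\xi$, $1\le j\le k$. Since $|a|\le1$, both $a(k\xi)-a(\xi)^k$ and $1-a(\xi)^ka(-k\xi)$ have norm at most $2k\sqrt{\psi(\xi)}$. Therefore
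$$E_0\big(1-|a(k\xi)|^2\big)\le4k\sqrt{\psi(\xi)}.$$
Given $D$, the variable $X_1$ has a density. So $E_0(1-|a(\zeta)|^2)$ is continuous and positive on the annulus $\delta/2\le|\zeta|\le\delta$, which contains $k\xi$. The lemma follows. $\square$

PROOF OF THEOREM 2(b). For $p\ge3$, Lemma 1 gives $\int_{|\xi|\le\delta}\psi^{-1}<\infty$. Put
$$e_\xi(z)=E[e^{i\xi\cdot\theta}|X,Y]-E[e^{i\xi\cdot\theta}|X]=e^{i\xi\cdot X_1}\,\overline{d(\xi)}.$$
Then $|e_\xi|\le2$, $E[e_\xi|X]=0$ and $e_\xi(z+\theta)=e^{i\xi\cdot\theta}e_\xi(z)$. Orthogonality of conditional expectations gives $E_0e_\xi=E_0|e_\xi|^2=\psi(\xi)$.

Let $\mathcal B$ be the Banach space, with the $L^1$ norm, of real integrable functions $s$ whose Fourier transform $\hat s(\xi)=\int s(\theta)e^{-i\xi\cdot\theta}d\theta$ vanishes for $|\xi|>\delta$. We use their continuous versions. Define the real functions
$$u_s(z)=(2\pi)^{-p}\int_{|\xi|\le\delta}\frac{\hat s(\xi)}{\psi(\xi)}\,e_\xi(z)\,d\xi,\qquad v_s(\theta)=E_\theta u_s^2.$$
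Fourier inversion gives
$$E[u_s|X]=0,\qquad E_\theta u_s=s(\theta),\qquad\sup|u_s|\le C\|s\|_1.$$
Plancherel's theorem, applied to $\theta\mapsto u_s(z+\theta)$, gives
$$\|v_s\|_1=(2\pi)^{-p}\int_{|\xi|\le\delta}\frac{|\hat s|^2}{\psi}\le C\|s\|_1^2.$$
By linearity of $s\mapsto u_s$ and the Cauchy–Schwarz inequality,
$$\|v_s-v_{s'}\|_1\le C\|s-s'\|_1\|s+s'\|_1. \tag{3.4}$$

The Fourier transform of $v_s$ vanishes for $|\xi|>2\delta$, so $v_s=v_s*\chi$ for a fixed Schwartz function $\chi$. Choose a probability density $\varphi\in\mathcal B$ with $\varphi(\theta)\gtrsim(1+|\theta|)^{-p-1}$. One is obtained by convolving $(1+|\theta|)^{-p-1}$ with the square of a nonzero real Schwartz function whose spectrum lies in $\{|\xi|\le\delta/2\}$, and normalizing. Then $|\chi|\le C_0\varphi$, and hence $v_s\le C_0\,v_s*\varphi$.

For small $\varepsilon$, (3.4) shows that $s\mapsto\varepsilon\varphi+C_0\,v_s*\varphi$ is a contraction of the ball of radius $2\varepsilon$ in $\mathcal B$. Its fixed point $s$ has $|u_s|\le1/2$, so $q=q_U(1+u_s)$ is a predictive density. Since $\log(1+u)\ge u-u^2$ for $|u|\le1/2$,
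$$G_q(\theta)\ge s(\theta)-v_s(\theta)\ge\varepsilon\varphi(\theta)>0.\qquad\square$$

LEMMA 2. *Let $\gamma:[0,\infty)\to(0,1]$ be nonincreasing and locally Lipschitz. Suppose that $b(t)=-t\gamma'(t)$ satisfies $b\le p\gamma$, and put $h(\theta)=\gamma(|\theta|)^2$. Then, for every $\eta\in\mathbb R^p$,*
$$\int\Phi(h(\theta),h(\theta+\eta))\,d\theta\le C_p\int_0^\infty b(t)^2t^{p-1}\log(1+|\eta|^2/t^2)\,dt.$$

PROOF. We use two elementary bounds. First, $\Phi(u^2,v^2)\lesssim(u-v)^2(1+|\log(u/v)|)$. Second, $\gamma(t)/\gamma(t')\le(t'/t)^p$ for $t\le t'$. Put $\zeta=|\eta|$.

On $\{|\theta|>2\zeta\}$ the logarithm in the first bound is bounded. The Cauchy–Schwarz inequality along the segment from $\theta$ to $\theta+\eta$ bounds the contribution of this region by a constant times
$$\zeta^2\int_\zeta^\infty b(t)^2t^{p-3}\,dt.$$

On $\{|\theta|\le2\zeta\}$, put $\rho=\min(|\theta|,|\theta+\eta|)$. The integrand is at most a constant times $(\gamma(\rho)-\gamma(3\zeta))^2(1+\log(3\zeta/\rho))$. By the Cauchy–Schwarz inequality,
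$$(\gamma(\rho)-\gamma(3\zeta))^2\le2\int_\rho^{3\zeta}b(t)^2(t/\rho)^{1/2}\,\frac{dt}t.$$
Integrating against $\rho^{p-1}(1+\log(3\zeta/\rho))\,d\rho$ and exchanging the integrals bounds the contribution of this region by a constant times
$$\int_0^{3\zeta}b(t)^2t^{p-1}(1+\log(3\zeta/t))\,dt.$$
Each of the two contributions is at most a constant times the asserted integral. $\square$

PROOF OF THEOREM 2(c). We use Blyth's method [4]. Suppose $G_q\ge0$ everywhere. Put $r'=(1+r)/2$ and $\Lambda=\log r'-\frac12\log r$. Then $\Lambda\ge0$, with equality only if $r=1$, and $E_\theta\Lambda\le E_\theta\log r'$.

Let $h$ be positive and integrable. The inequality $\log u\le u-1$ gives
$$h(\theta)\log r'\le\Phi(h(\theta),h(T))+h(T)(r'-1).$$
The last term has nonpositive $Q$-integral, because $E[r'|X]\le1$ and $\int h(T)\,dQ=\int h\,d\theta<\infty$. Thus
$$\int h(\theta)E_\theta\Lambda\,d\theta\le E_0\int\Phi(h(\theta),h(\theta+T))\,d\theta. \tag{3.5}$$

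Put $\omega(t)=1/(t^p\Psi(t))$. This function is continuous and positive, $t^p\omega(t)$ is nondecreasing, and $\int_1^\infty\omega(t)\,dt/t=\infty$ by (3.1). For small $\varepsilon>0$, let $\gamma=1$ on $[0,1]$ and
$$\gamma(t)=1-\varepsilon\int_1^t\omega(v)\,\frac{dv}v$$
up to the first point $t_*$ at which $p\gamma(t_*)=\varepsilon\omega(t_*)$. This point is reached before $\gamma$ vanishes. For $t>t_*$, put $\gamma(t)=\gamma(t_*)(t_*/t)^p$.

Then $b\le\min(p\gamma,\varepsilon\omega)$, and $h=\gamma(|\cdot|)^2$ is integrable. By Lemma 2, the right side of (3.5) is at most
$$C_p\int\frac{b(t)^2}{\omega(t)}\,\frac{dt}t\le C_p\,\varepsilon\int b(t)\,\frac{dt}t\le C_p\,\varepsilon.$$
As $\varepsilon\downarrow0$, $h\to1$ pointwise. Fatou's lemma gives $r=1$ $M$-almost everywhere, so $q_U$ is admissible.

Finally,
$$\Psi(t)=\int_0^\infty\frac{2v}{t^2+v^2}\,P_0(|T|>v)\,dv. \tag{3.6}$$
A tail of order $v^{-p}$ gives $\Psi(t)=O(t^{-1})$ if $p=1$, and $\Psi(t)=O(t^{-2}\log t)$ if $p=2$. In both cases (3.1) holds. $\square$

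PROOF OF THEOREM 3(a). Put $l=\lceil n/2\rceil$ and let $T$ be the coordinatewise lower median. If a coordinate of $T$ exceeds $t$ in absolute value, so does that coordinate of at least $l$ observations. Hence $P_0(|T|>t)=O(t^{-\alpha l})$, and Theorem 2(c) applies.

For sharpness, let $b$ range over $0$ and the vectors $\pm2^je_i$, $j\ge0$, where $e_1,\dots,e_p$ is the standard basis. Let $f$ be proportional to $(1+|b|)^{-\alpha}$ on each cube $b+[0,1)^p$, and zero elsewhere. Its tail is $O(t^{-\alpha})$.

Fix a large $b$. With $P_0$-probability $\gtrsim|b|^{-\alpha l}$, the first $l$ observations lie in $b+[\frac13,\frac23]^p$ and the others lie in $[\frac13,\frac23]^p$. On this event the likelihood is $\gtrsim|b|^{-\alpha(n-l)}$ throughout the cube $C_b=b+(-\frac13,\frac13)^p$. Also $\bar f_\nu(x)\lesssim|b|^{-\alpha(n-l)}$. This is trivial if $n=1$. If $n\ge2$, every parameter value is at distance $\gtrsim|b|$ from one of the two groups, and each group has at least $n-l$ members.

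It follows that $P(W\in C_b)\gtrsim|b|^{-\alpha l}$. For small $\xi$, choose $b$ along the largest coordinate of $\xi$ with $1\le|\xi\cdot b|<2$. This gives $1-\hat K(\xi)\gtrsim|\xi|^{\alpha l}$. If $\alpha l<p$, the walk is transient, and Theorem 1 applies. $\square$

PROOF OF THEOREM 3(b). We use Karamata's theorem on integrals of regularly varying functions [3]. In particular, $P_0(|X_1|>t)\asymp\tau(t)$ for $t\ge1$.

*Suppose the integral in (3.2) converges.* We claim that for large $t=|w|$,
$$K(w)\gtrsim t^{-p}\tau(t)^\kappa.$$
For $n=1$, restrict the integral defining $K$ to $|x_1|\le1$. For $n\ge2$, restrict it to
$$|x_1|\le1,\qquad|x_2-w|\le1,\qquad|x_j-jw|\le t/4\quad(3\le j\le n).$$
These points are at least $t/2$ apart. Splitting the integral for $\bar f_\nu(x)$ according to the nearest point gives $\bar f_\nu(x)\lesssim f_*(t)^{n-1}$. The numerator is $\gtrsim f_*(t)^{2(n-1)}$, and the region has volume $\asymp t^{p(n-2)}$. This proves the claim.

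Integrating over $|w|\le1/|\xi|$ now gives $1-\hat K(\xi)\gtrsim|\xi|^2V(1/|\xi|)$ for small $\xi$. The walk is therefore transient, and $q_U$ is inadmissible by Theorem 1.

*Suppose the integral diverges.* Then $p\le2$, because $V$ is increasing. Take $T=X_1$ if $n\le2$. Otherwise, let $T$ be the first member of the closest pair of observations. We claim that
$$P_0(|T|>t)\lesssim\begin{cases}\tau(t)^\kappa,&\kappa\alpha\le p,\\ t^{-p},&\kappa\alpha>p.\end{cases} \tag{3.7}$$

This is clear for $n\le2$. For $n\ge3$, let $S$ be the second smallest of the $|X_i|$. Then $P_0(S>t/4)\lesssim\tau(t)^{n-1}$. If $S\le t/4$ and $|T|>t$, some pair satisfies $|X_i|>t$ and $|X_i-X_j|\le2S$. In that case $|X_j|>t/2$, so $n\ge4$ and $S$ is the second smallest norm among the other $n-2$ observations. Conditioning on those observations bounds the probability of this event by a constant times
$$\tau(t)f_*(t)\Big(1+\int_1^tv^{p-1}\tau(v)^{n-3}\,dv\Big).$$
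This is $O(\tau(t)^{n-1})$ if $(n-3)\alpha<p$, and is $t^{-p-2\alpha+o(1)}$ otherwise. Thus (3.7) holds.

If $\kappa\alpha>p$, Theorem 2(c) applies directly. If $\kappa\alpha\le p$, (3.6) gives
$$\Psi(t)\lesssim t^{-2}V(t)+\int_t^\infty\tau(v)^\kappa\,\frac{dv}v\lesssim t^{-2}V(t),$$
so (3.2) implies (3.1). In both cases $q_U$ is admissible, and the walk is recurrent by Theorem 1. $\square$

PROOF OF THEOREM 3(c). We use widely separated scales, as in Shepp's recurrent walks with large steps [23]. Let $t_1$ be sufficiently large, and define
$$\log t_{k+1}=t_k^{19/10},\qquad a_{k+1}=t_k^{-2},\qquad L_k=t_k^{1/4}.$$
Let $U_k$ be the uniform law on $[-t_k,t_k]$. Let $f$ be the density of a standard normal variable plus an independent compound Poisson variable with Lévy measure $\sum_{k\ge2}a_kU_k$.

Convolution preserves symmetric unimodality [25], so $f$ and $K=f*f$ are symmetric and unimodal. In particular, both are at most $1/(2|v|)$ at $v$. Here $q_U(y|x)=K(y-x)$. The risk is finite because $f$ is bounded and $\sum_ka_k\log(1+t_k)<\infty$.

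For $|\xi|\le t_k^{-2}$,
$$1-\hat K(\xi)\le\xi^2+\xi^2t_k^2+4\sum_{j>k}a_j\le10\,t_k^{-2}.$$
The integral of $(1-\hat K)^{-1}$ over each of these shrinking intervals is at least $1/5$. Hence the walk is recurrent.

Define the disjoint zones $Z_k=\{t_k/4\le|x|\le2t_k\}$, $k\ge2$. Put $q=q_U$ outside the zones, and
$$q(y|x)=(1-L_k^{-1})K(y-x)+\frac{\mathbf 1\{|y|\le L_k\}}{2L_k^2},\qquad x\in Z_k.$$
Fix $\theta$, and let $k\ge1$ be the least index with $|\theta|\le L_{k+1}/2$.

On $Z_j$ the negative part of $\log r$ is at most $2/L_j\le1$. Zones with $j\ge k$ therefore contribute at most $2/L_k$ to its expectation. Zones with $j<k$ exist only if $k\ge3$, and then $|\theta|>L_k/2$. They lie in $[-2t_{k-1},2t_{k-1}]$, where $f(x-\theta)\le2/L_k$, so they contribute at most $8t_{k-1}/L_k$. Thus
$$E_\theta(\log r)^-\le t_k^{-1/5}.$$

Now consider the event that both normal components have modulus at most $1$, that $Y$ has no jump, and that $X$ has exactly one jump, drawn from $U_{k+1}$ and of modulus at least $t_{k+1}/2$. Its probability is at least $a_{k+1}/16$. On this event $X\in Z_{k+1}$, $|Y|\le L_{k+1}$ and $K(Y-X)\le2/t_{k+1}$. Hence $r\ge t_{k+1}^{1/2}/4\ge t_{k+1}^{1/4}$, and
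$$E_\theta(\log r)^+\ge\frac{a_{k+1}\log t_{k+1}}{64}=\frac{t_k^{-1/10}}{64}>t_k^{-1/5}.$$
So $G_q(\theta)>0$ for every $\theta$. $\square$

This example shows that the boundedness of $r$ cannot be removed from Theorem 1(ii).

## APPENDIX: THE RESAMPLING CHAIN

For a subset $S\subset\{1,\dots,N\}$ of size $n$, let $E_S$ be conditional expectation under $Q$ given the observations indexed by $S$. Acting on functions of $z$, it redraws the other observations from $q_\nu$. Let $P$ be the average of the operators $E_S$. It is a Markov operator, is self-adjoint on $L^2(M)$, preserves $M$, and maps symmetric functions to symmetric functions. For symmetric $F\in L^2(M)$, its Dirichlet form is
$$\mathcal D(F)=\int F(F-PF)\,dM=\|F-E[F|X]\|^2.$$

The next lemma rests on Hoeffding's decomposition [15], which is used in a similar way for Pitman estimators in [16].

LEMMA 3. *If $F\in L^2(M)$ is symmetric and $g(\theta)=E_\theta F$, then*
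$$\mathcal E(g)\le\big(1+\sqrt{N/m}\big)^2\,\mathcal D(F).$$

PROOF. Decompose $F$ orthogonally under the product measure $P_\theta$. Conditioning on $X$ retains the fraction $\binom nk/\binom Nk\le n/N$ of the variance of the component of order $k\ge1$. Since $E_\theta[F|X]$ is the best predictor of $F$ from $X$ under $P_\theta$,
$$E_\theta(F-E[F|X])^2\ge E_\theta(F-E_\theta[F|X])^2\ge\frac mN\operatorname{Var}_\theta F.$$
Integration against $\nu$ gives $\|F-g\|^2\le(N/m)\mathcal D(F)$. Therefore
$$\mathcal E(g)^{1/2}\le\|g-E[F|X]\|\le\|g-F\|+\mathcal D(F)^{1/2},$$
which proves the lemma. $\square$

LEMMA 4. *If Eaton's chain is not recurrent, there is a symmetric function $F$ with $0\le F\le1$ and $PF\le F$ such that $PF<F$ on a set of positive $M$-measure.*

PROOF. For a symmetric set $A$ with $M(A)<\infty$ and for $0<s\le1$, put
$$F_{A,s}=\sum_{k\ge0}(s\mathbf 1_{A^c}P)^k\mathbf 1_A.$$
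The function $F_{A,1}$ is the probability that the chain hits $A$. It is symmetric, takes values in $[0,1]$, and satisfies $PF_{A,1}\le F_{A,1}$. Suppose that equality holds almost everywhere for every such $A$.

For $s<1$, the function $F_{A,s}$ is bounded and integrable. It equals $1$ on $A$ and $sPF_{A,s}$ off $A$. Hence
$$\mathcal D(F_{A,s})\le\int_A(1-PF_{A,s})\,dM.$$
As $s\uparrow1$, the right side tends to $\int_A(1-PF_{A,1})\,dM=0$.

Take symmetric sets $A_j$ of finite measure increasing to a set of full measure. Choose $s_j<1$ so that $\mathcal D(F_{A_j,s_j})\le1/j$. By Lemma 3, the functions $g_j(\theta)=E_\theta F_{A_j,s_j}$ satisfy (2.1). This contradicts the hypothesis. $\square$

PROOF OF THEOREM 1. Assume (i). Take $F$ from Lemma 4, and put
$$H=1+\varepsilon F,\qquad q=q_\nu\,\frac H{E[H|X]}.$$
This is a predictive density, and $(1+\varepsilon)^{-1}\le r\le1+\varepsilon$. By the symmetry of $H$ and Jensen's inequality,
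$$\frac1{N!}\sum_\sigma\log r(\sigma z)=\log H-\binom Nn^{-1}\sum_S\log E_SH\ge\log\frac H{PH}\ge0.$$
The last inequality is strict on a set of positive $M$-measure. This proves (iii). Each $P_\theta$ is exchangeable, so taking expectations proves (ii) and the final assertions of the theorem.

Conversely, assume (ii) or (iii). Under (ii), put $r'=(1+r)/2$. Under (iii), put $r'=\min\{(1+r)/2,\,2^{N!}\}$. In the second case $\prod_\sigma r'(\sigma z)\ge1$ almost everywhere. Indeed, if no factor is truncated, this follows from $(1+r)/2\ge\sqrt r$. If some factor is truncated, it follows because all the others are at least $1/2$.

In both cases $u=r'-1$ is bounded, is not almost everywhere zero, and satisfies
$$u\ge-\tfrac12,\qquad E[u|X]\le0,\qquad E_\theta\log(1+u)\ge0\quad\text{for all }\theta.$$
Since $u$ is bounded, $\log(1+u)\le u-cu^2$ for some $c>0$. For $g\in L^2(\nu)$ and $\bar g=E[g|X]$, we obtain
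$$c\|gu\|^2\le\int g^2u\,dQ\le\int(g^2-\bar g^2)u\,dQ\le2\|gu\|\,\mathcal E(g)^{1/2}+\tfrac12\mathcal E(g).$$
The last step uses $g^2-\bar g^2=2g(g-\bar g)-(g-\bar g)^2$.

If the chain were recurrent, the sequence in (2.1) would give $\|g_ju\|\to0$. Fatou's lemma would then force $u=0$ almost everywhere, a contradiction. Hence (i) holds. $\square$
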